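\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}

\title{On the non-uniqueness of complete Ricci flows\\ in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether a complete Ricci flow is determined by its smooth initial metric. Topping proved that on surfaces it always is, and Lee proved that in every dimension it is among flows with a scaling-invariant curvature bound.

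We show that uniqueness fails in dimension three. Every noncompact three-manifold carries a smooth complete metric from which there start uncountably many pairwise non-isometric complete Ricci flows. These are smooth down to $t=0$, have bounded geometry at each positive time, and satisfy $|\Rm|\le Ct^{-\gamma}$ for any prescribed $\gamma>2$.

Consequently, uniqueness of complete Ricci flows fails on $\R^n$ for every $n\geq3$.
\end{abstract}

\section{Introduction}

A \emph{Ricci flow} on a manifold $M$ is a solution of
\[
\partial_tg(t)=-2\Ric(g(t)).
\]
Our flows are smooth on $M\times[0,T]$, initial time included. We call a flow \emph{complete} if $g(t)$ is complete for every $t\in[0,T]$.

Flower \cite{Flo} and Flower--Lee--Schulze \cite{FLS} have recently shown that certain singular spaces determine the Ricci flows coming out of them. As is pointed out in \cite{Flo}, the more basic question of whether a smooth complete metric determines its complete Ricci flow is unanswered in general. For the heat equation, uniqueness on a noncompact space needs a growth condition. For the Ricci flow, completeness has so far been able to take the place of such a condition. It always does on surfaces \cite{Top15}. In dimension three, Hamilton--Ivey pinching holds along every complete flow \cite{Che}, and even flows through singularities of closed manifolds are unique \cite{BK}, so one might expect the same. We show that this expectation is false.

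A metric has \emph{bounded geometry} if it is complete, its injectivity radius has a positive lower bound, and its curvature and each covariant derivative of the curvature are bounded.

\begin{theorem}\label{main}
Let $(M,g_*)$ be a connected noncompact three-manifold of bounded geometry whose Ricci flow $g_*(t)$ exists with bounded curvature for $t\in[0,T]$. Let $K\subset M$ be compact, and let $\gamma>2$ and $\eps>0$. Then there are a smooth complete metric $g_\infty$ on $M$, equal to $g_*$ on $K$, and complete Ricci flows $g_\omega(t)$, $\omega\in\{0,1\}^{\mathbb N}$, smooth on $M\times[0,T]$, with the following properties.
\begin{enumerate}
\item[(i)] $g_\omega(0)=g_\infty$ for every $\omega$.
\item[(ii)] For $t\in(0,T]$, the metric $g_\omega(t)$ has bounded geometry, and
\[
\sup_M|\Rm(g_\omega(t))|\le\sup_M|\Rm(g_*(t))|+\eps t^{-\gamma}.
\]
\item[(iii)] The functions $t\mapsto\sup_M|\Rm(g_\omega(t))|$ are pairwise distinct. If $\omega\ne\omega'$, then there is no $t\in(0,T]$ for which $(M,g_\omega(t))$ and $(M,g_{\omega'}(t))$ are isometric.
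\end{enumerate}
\end{theorem}

\begin{remark}
The metric $g_\infty$ has unbounded curvature. The construction says nothing about initial metrics with curvature bounds, or about exponents $\gamma\le2$.
\end{remark}

\subsection{Existing results}

Uniqueness on closed manifolds is due to Hamilton \cite{Ham82}. For complete flows of bounded curvature it was proved by Chen and Zhu \cite{CZ}, and by another method by Kotschwar \cite{Kot14}. Lee \cite{Lee} weakened the bound to $|\Rm|\le\alpha/t$. The results of \cite{Flo,FLS} for singular initial data also assume this bound.

Other results assume nothing about the flow except completeness. Topping's theorem \cite{Top15} covers all surfaces. In dimension three, Chen \cite{Che} treated non-collapsed initial metrics with bounded nonnegative sectional curvature, and Lee \cite{Lee} treated uniformly non-collapsed initial metrics with $\Ric\geq0$. Huang and Peng \cite{HP} have treated initial metrics of bounded geometry in all dimensions.

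On surfaces, uniqueness fails if the initial metric is attained in a weaker sense. Topping's contracting cusp \cite{Top12} lives on a different manifold from its initial metric, and the example of Topping and Yin \cite{TY24} attains its initial metric only at the level of distances. In Theorem \ref{main} the initial metric is attained smoothly, on the same manifold.

\subsection{Consequences of the main result}

The first consequence is that neither the topology of $M$ nor the geometry of a compact region can ensure uniqueness.

\begin{corollary}\label{cor1}
Any smooth metric on a connected noncompact three-manifold can be changed, outside any given compact set, into a complete metric from which there start uncountably many pairwise non-isometric complete Ricci flows.
\end{corollary}

The second is that Topping's theorem holds in no higher dimension, and that Lee's bound cannot be replaced by $\alpha t^{-\gamma}$ with $\gamma>2$.

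\begin{corollary}\label{cor2}
For every $n\geq3$ and $\gamma>2$, there is a smooth complete metric on $\R^n$ from which there start uncountably many pairwise non-isometric complete Ricci flows, defined for $t\in[0,1]$ and satisfying $|\Rm|\le t^{-\gamma}$.
\end{corollary}

\subsection{Proof strategy, and outline of this paper}

We begin with two initial metrics whose flows differ. We then push the difference between the metrics off to infinity, while keeping the difference between the flows.

The difference is stored in \emph{switches}. A switch is a flat solid torus $D\times S^1$ in which we may or may not multiply the metric of $D$ by a function $1+\beta$. We show that a switch can be replaced by finitely many new switches, as far away as we like, with an arbitrarily small effect on either flow. This takes two operations.

The first operation \emph{reroutes} a switch. We replace it by many thin switches, which are wound tightly through the old one and then led out to a distant region and back. Ricci flow on a surface averages the conformal factor, so the thin switches together have the same effect as the old one.

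The second operation \emph{localises} a switch $D\times S^1$ to $D\times J$, where $J\subset S^1$ is any arc; we will take an arc in the distant region. We attach many long thin fingers to $D$. Each finger is consumed by a cigar moving in from its tip, and its area ends up in $D$. This is the behaviour of the contracting cusp \cite{Top12}; thin cigars are also the building blocks of the examples in \cite{GT}. Deep inside each finger we make the circle $S^1$ extremely short, as in the drawstrings of \cite{LNN,KX}, and we put a new switch there, above $J$. Because the circle is short, the effect of this switch spreads around it almost at once and lengthens the whole finger. The cigar then delivers the extra area to all of $D\times S^1$. The short circles are shortcuts between $J$ and the rest of $S^1$, but they lie too deep to spoil the completeness of the initial metric, and they soon disappear.

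To follow the flow through these stages we need a stability estimate that loses only a power of the curvature, rather than an exponential. In dimension three this comes from an inequality of Anderson and Chow \cite{AC}, which Bamler and Kleiner \cite{BK} used in a similar way to prove uniqueness.

We deduce the corollaries in \S\ref{S:cons} and prove the stability estimate in \S\ref{S:DT}. In \S\ref{S:surf} we prove two lemmas about surfaces. The two operations occupy \S\ref{S:route} and \S\ref{S:local}, and we iterate them in \S\ref{S:final}. The results that we quote are stated in the appendix.

\section{Proofs of consequences of the main theorem}\label{S:cons}

\begin{proof}[Proof of Corollary \ref{cor1}]
Every manifold has a metric of bounded geometry \cite{Gre}. Using a cutoff function, we may change it on a compact set so that it agrees with the given metric on the given compact set. The result has a Ricci flow of bounded curvature for a short time, and Theorem \ref{main} applies.
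\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Apply Theorem \ref{main} to Euclidean $\R^3$ with $T=\eps=1$, and take the product with $\R^{n-3}$. This does not change $\sup|\Rm|$.
\end{proof}

\section{Ricci-DeTurck flow}\label{S:DT}

From now on $M$, $g_*$, $T$ and $\gamma$ are as in Theorem \ref{main}, and $d_*$ is the distance of $g_*$. A metric on $M$ is \emph{tame} if it is uniformly equivalent to $g_*$ and each of its $g_*$-covariant derivatives is bounded. For tame $g$ we write $g(t)$ for its Ricci flow of bounded curvature (Theorem \ref{A:basic}), which remains tame. We call $g$ \emph{good} if $g(t)$ exists on $[0,T]$. We use the maximum principle only for complete metrics of bounded curvature, and for functions that are bounded on the relevant side.

Let $\Rm(h)_{ij}=R_{ikjl}h^{kl}$, with the sign chosen so that $\Rm(g)=\Ric$. Let $\lambda$ be the largest eigenvalue of this operator on symmetric $2$-tensors.

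\begin{lemma}[Anderson--Chow \cite{AC}]\label{AC}
In dimension three, $\lambda\geq0$. If $\kappa\geq0$ and $R+\kappa>0$, then $\lambda\le|\Ric|^2/(R+\kappa)+\kappa$.
\end{lemma}

\begin{proof}
In an orthonormal basis diagonalising $h$, we have $\langle\Rm(h),h\rangle=\sum_{i\ne j}K_{ij}h_ih_j$, where $K_{ij}$ are the sectional curvatures. This quadratic form has trace zero, so $\lambda\geq0$.

Suppose first that $\kappa=0$. Write $a,b,c$ for the three curvatures, and put $s=a+b+c=R/2$ and $q=a^2+b^2+c^2$. The form has characteristic polynomial $x^3-qx-2abc$, which is increasing for $x\geq\sqrt q$. Also $|\Ric|^2/R\geq x_0:=(s^2+q)/2s\geq\max\{\sqrt q,2s/3\}$. Since
\[
x_0^2-q=(ab+bc+ca)^2/s^2\geq\max\{0,3abc/s\},
\]
the polynomial is nonnegative at $x_0$, and so $x_0$ bounds its roots.

For general $\kappa$, add a tensor of constant sectional curvature $\kappa/6$. This increases $R$ by $\kappa$, increases $|\Ric|^2$ by at most $\frac23\kappa(R+\kappa)$, and decreases $\lambda$ by at most $\kappa/6$.
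\end{proof}

\begin{proposition}\label{stab}
There is a universal $N\geq1$ with the following property. Let $\tau>0$, $\Theta\geq2$ and $0<\eps\le\Theta^{-2N}$. Let $\hat g(t)$, $t\in[0,\tau]$, be a smooth family of uniformly tame metrics, put $E=\partial_t\hat g+2\Ric(\hat g)$, and suppose that
\[
|\nabla^k\Rm(\hat g)|\le(\Theta/\tau)^{1+k/2},\qquad|\nabla^kE|\le\eps\tau^{-1-k/2}\qquad(0\le k\le10).
\]
If $g$ is tame and $|g-\hat g(0)|\le\eps$, then $g(t)$ exists on $[0,\tau]$. Moreover $g(t)=\Phi_t^*(\hat g(t)+h(t))$, where $\hat g(t)+h(t)$ is tame, the $\Phi_t$ are diffeomorphisms with $\Phi_0=\mathrm{id}$, and
\begin{gather}
|\nabla^kh|\le\Theta^N\eps\,t^{-k/2}\quad(k=0,1,2),\qquad|\partial_t\Phi_t|\le\Theta^N\eps\,t^{-1/2},\label{stab1}\\
|\Rm(g(t))|\le C\Theta/\tau+C\min\{\sup|\Rm(g)|,\,1/t\}.\label{stab2}
\end{gather}
Here $C$ is universal, and in \eqref{stab1} norms and derivatives are those of $\hat g(t)$.
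\end{proposition}

\begin{proof}
By scaling, let $\tau=1$. Let $\tilde g=\hat g+h$ be the Ricci-DeTurck flow from $g$ with background $\hat g(t)$, as in Theorem \ref{A:DT}, and put $L=\partial_t-\tilde g^{ab}\nabla_a\nabla_b$. All curvatures below are those of $\hat g$. We work on a time interval on which $|h|\le c\Theta^{-2}$, for a small universal $c$.

By \eqref{hevol}, with $\mathcal E=|\nabla h|^2+\Theta|h|^2+\eps$,
\[
L|h|^2\le-2\tilde g^{ab}\langle\nabla_ah,\nabla_bh\rangle+4\lambda|h|^2+C|h|\mathcal E.
\]
The Ricci terms have cancelled against the time derivative of the norm. By Kato's inequality, $L|h|\le2\lambda|h|+C\mathcal E$ where $h\ne0$. Put $f=|h|+C_1|h|^2$, with $C_1$ large enough that the good gradient term from $|h|^2$ absorbs the others. Then, where $h\neq0$,
\begin{equation}\label{feq}
Lf\le2\lambda f+C\Theta f^2+C\eps\le(2\lambda+1)f+C\eps.
\end{equation}

We next build a supersolution. The scalar curvature satisfies $(\partial_t-\Delta)R=2|\Ric|^2+O(\Theta\eps)$. Choose $t_0=c/\Theta$, so that $|R|\le1/t_0$, and put $\kappa(t)=4/(t+t_0)\geq2$. Since $2|\Ric|^2\geq\frac23R^2$ and $\kappa'=-\kappa^2/4$, the maximum principle gives $R\geq-\kappa/2$. So $W=R+\kappa\geq\kappa/2\geq1$, and Lemma \ref{AC} gives
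\[
LW\geq2|\Ric|^2-\tfrac14\kappa^2-C\Theta^2(|h|+\eps)\geq(2\lambda-3\kappa)W.
\]
Hence $B=(1+t/t_0)^{20}W$ satisfies
\[
LB\geq(2\lambda+2\kappa)B\geq(2\lambda+1)B+1.
\]
Comparing with \eqref{feq}, we get $f\le C\eps B\le C\Theta^{21}\eps$.

For large $N$ this improves the assumed bound on $h$, so the solution exists up to $t=1$. The interior estimates of Theorem \ref{A:DT} give \eqref{stab1}, because the DeTurck vector field is $O(|\nabla h|)$. It follows that $|\Rm(g(t))|\le C\Theta+C/t$. Together with the doubling time estimate, this gives \eqref{stab2}.
\end{proof}

We measure the closeness of two flows as follows.

\begin{definition}\label{defD}
For good metrics $g,g'$, let $\D(g,g')$ be the infimum of those $\eps>0$ with the following property. For each $t\in(0,T]$ there is a diffeomorphism $\Phi$ of $M$ such that, for all $x\in M$,
\[
d_*(x,\Phi(x))\le\eps,\qquad\big||\Rm(g'(t))|(x)-|\Rm(g(t))|(\Phi(x))\big|\le\eps t^{-\gamma},
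\]
and such that $e^{-\eps}g'(t)\le\Phi^*g(t)\le e^\eps g'(t)$ if $t\geq\eps$.
\end{definition}

Composing diffeomorphisms shows that $\D$ satisfies the triangle inequality. The condition on $d_*(x,\Phi(x))$ is what will keep our limit flows complete.

\begin{lemma}\label{crit}
Let $g$ be good, and let $g_a$ be tame metrics whose flows exist up to times $s_a\geq0$. Suppose that there are diffeomorphisms $\Psi_a$ such that $(\Psi_a)_*g_a(s_a)$ is tame and, as $a\to0$,
\[
s_a\to0,\qquad\sup_{M\times[0,s_a]}t^\gamma|\Rm(g_a(t))|\to0,\qquad\sup_Md_*(x,\Psi_a(x))\to0,
\]
and $(\Psi_a)_*g_a(s_a)\to g$ uniformly. Then $g_a$ is good for small $a$, and $\D(g_a,g)\to0$.

In particular, this conclusion holds if $g_a\to g$ uniformly.
\end{lemma}

\begin{proof}
Apply Proposition \ref{stab} to $(\Psi_a)_*g_a(s_a)$, with $\hat g(t)=g(t)$, a fixed $\Theta$, and $\eps=\eps_a\to0$. This shows that $g_a$ is good. For $t\le2s_a$ take $\Phi=\mathrm{id}$ in Definition \ref{defD}, and use \eqref{stab2}. For $t>2s_a$ take $\Phi=\Phi_{t-s_a}\circ\Psi_a$. By \eqref{stab1}, the metrics then differ by $O(\eps_a+s_a)$ and their curvatures by $O(\eps_a/t+s_a)$. For the last assertion, take $s_a=0$.
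\end{proof}

\section{Ricci flow on surfaces}\label{S:surf}

A family $u(t)|dx|^2$ on a planar domain is a Ricci flow exactly when
\begin{equation}\label{log}
\partial_tu=\Delta_0\log u,
\end{equation}
where $\Delta_0$ is the Euclidean Laplacian. The first lemma uses Hamilton's potential function argument \cite{Ham88}.

\begin{lemma}\label{2d}
Let $P\subset\R^2$ be finite, and let $u_0|dx|^2$ be a complete metric on $\R^2\setminus P$ with $u_0\geq1$. Suppose that for some $\rho>0$, in this metric,
\[
|\nabla\log u_0|\le C_0\rho^{-1},\qquad|\nabla^kR|\le C_k\rho^{-2-k}\quad(k\geq0).
\]
Then its Ricci flow $u(t)|dx|^2$ exists for all time and satisfies the same bounds, with new constants depending only on the $C_k$. Moreover $1\le u(t)\le(1+Ct\rho^{-2})u_0$.
\end{lemma}

\begin{proof}
The function $v=\log u$ satisfies $\partial_tv=\Delta v=-R$. Therefore
\[
(\partial_t-\Delta)|\nabla v|^2=-2|\nabla^2v|^2\le-R^2,\qquad(\partial_t-\Delta)R=R^2.
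\]
The maximum principle gives $v\geq0$, $R+|\nabla v|^2\le C\rho^{-2}$ and $R\geq-1/(t+c\rho^2)$. The last inequality integrates to the upper bound for $u$. Shi's estimates give the rest.
\end{proof}

\begin{lemma}\label{hom}
Let $u_k\geq1$ be smooth solutions of \eqref{log} on $\R^2\times[0,2)$. If $u_k(\cdot,0)$ converges weakly, as a measure, to a constant $\bar u$, then $u_k(0,1)\to\bar u$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{A:TY} with $r^2=t_0/4\bar u$, for times $t\in[t_0,2t_0)$ and any $t_0\le1$. It shows that on each compact subset of $\R^2\times(0,2)$ we have $u_k\le C\bar u$ for large $k$, with $C$ universal. So a subsequence converges smoothly, for $t>0$, to a solution $u$ with $1\le u\le C\bar u$.

Let $\zeta$ be the fourth power of a cutoff function, so that $|\Delta_0\zeta|\le C\zeta^{1/2}$. Since $0\le\log u_k\le2u_k^{1/2}$, we have $\frac d{dt}\int\zeta u_k\le C(\int\zeta u_k)^{1/2}$. Hence $\log u_k$ is bounded in $L^1_{\rm loc}$, uniformly in $k$ and $t\le1$. It follows from \eqref{log} that $u(t)\to\bar u$ weakly as $t\searrow0$.

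The function $F=\int_0^t\log(u/\bar u)\,ds$ therefore satisfies $\Delta_0F=u-\bar u$. So $\partial_tF=A\,\Delta_0F$, where $A$ lies between positive constants. As $|F|\le Ct$, the maximum principle gives $F\equiv0$, and so $u\equiv\bar u$.
\end{proof}

\section{Rerouting switches}\label{S:route}

\begin{definition}
A \emph{switch} for a tame metric $g$ is an embedded solid torus $Q=\overline D\times\R/L\Z$ in $M$ on which $g=|dx|^2+dz^2$, together with a function $0\le\beta\in C_c^\infty(D)$. The switch is \emph{round} if $D\subset\R^2$ is a disc. It is \emph{rectangular} if $D=I_1\times I_2$ is a rectangle and $\beta=\beta_1(x_1)\beta_2(x_2)$ with $0\le\beta_i\in C_c^\infty(I_i)$. \emph{Turning it on} replaces $g$ by the metric $g^\beta$ which equals $(1+\beta)|dx|^2+dz^2$ on $Q$ and $g$ elsewhere.

A \emph{circuit} consists of a tame \emph{base metric} $g$ and finitely many disjoint switches for $g$, each labelled by a positive integer. For $\omega\in\{0,1\}^{\mathbb N}$, let $g^\omega$ be obtained by turning on the switches whose label $k$ has $\omega_k=1$. We require each of these finitely many metrics to be good. The \emph{distance} between circuits with base metrics $g$ and $g'$ is $\max_\omega\D(g^\omega,g'^{\,\omega})$.
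\end{definition}

\begin{proposition}\label{route}
Let $Q$ be a rectangular switch of a circuit with base metric $g$. Let $\Omega\supset Q$ be a connected open set disjoint from the other switches, let $O\subset\Omega\setminus Q$ be open and nonempty, and let $\eps>0$. Then there is a circuit within distance $\eps$ in which $Q$ is replaced by finitely many round switches with the same label, such that:
\begin{enumerate}
\item[(a)] each new switch $\overline{D'}\times S^1$ lies in $\Omega$, and $\overline{D'}\times J\subset O$ for some open arc $J\subset S^1$;
\item[(b)] the new base metric equals $g$ outside $\Omega$, and is at least $e^{-\eps}g$ everywhere.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $\beta\not\equiv0$. The construction takes place in $\Omega$, so it does not depend on the settings of the other switches. We fix these settings and regard them as part of $g$.

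\emph{The curves.} Choose a closed interval $I\subset I_2$ whose interior contains the support of $\beta_2$. Since $\Omega\setminus Q$ is connected, we can attach a band in $\Omega\setminus Q$ to the two ends of the strip $\overline{I_1}\times I\times\{0\}$ to form an embedded annulus. This annulus is foliated by closed curves $\Gamma_s$, $s\in I$, with $\Gamma_s\cap Q=\overline{I_1}\times\{s\}\times\{0\}$. We choose the band so that these curves are orientation-preserving and some crosscut of the band lies in $O$.

Let $a\to0$ through values for which $a^{-1}\int\beta_1$ is an integer. For each $s\in I\cap a\Z$, replace the segment $\Gamma_s\cap Q$ by the graph
\[
x_2=s,\qquad z=H_a(x_1):=\frac La\int_{-\infty}^{x_1}\beta_1 .
\]
This gives finitely many disjoint smooth closed curves $\Gamma_{a,s}$.

We examine these curves at scale $a$. Take any points $q_a\in M$, rescale $g$ by $a^{-2}$ about $q_a$, and pass to a subsequence. The metrics converge to Euclidean $\R^3$. We claim that the curves converge smoothly to a family of parallel lines, at mutual distances at least some fixed $c>0$. We may assume that $q_a\to q$, since otherwise there are no lines.

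If $q$ is not in the interior of $Q$, then the curves near $q$ are leaves of a fixed annulus, and the lines form at most one row. Otherwise, let $b_a$ be the value of $\beta_1$ at $q_a$, and note that $\beta_1=b_a+O(a)$ within distance $O(a)$ of $q_a$. There are two cases.
\begin{itemize}
\item Suppose that $b_a/a$ is bounded. Then $\beta_1'\to0$ at $q_a$, because $\beta_1\geq0$. So the rescaled graphs have bounded slope and their higher derivatives tend to zero. The lines form at most one row.
\item Suppose that $b_a/a\to\infty$. Then $\beta_1/b_a\to1$ smoothly at scale $a$. The graphs become vertical, and successive windings are $(1+o(1))a/b_a$ apart. If $\beta_1(q)>0$, the lines pass through a translate of the lattice $\beta_1(q)^{-1}\Z\times\Z$, restricted to the rows with $s\in I$. If $\beta_1(q)=0$, they form at most one row.
\end{itemize}
This proves the claim.

\emph{The switches.} For small $a$, the tubes of radius $ca/3$ about the curves are therefore embedded and disjoint. Take Fermi coordinates $(x',z')$ in them, using normal frames that rotate at a bounded rate relative to parallel transport. At scale $a$, the metric $|dx'|^2+dz'^2$ differs from $g$ by $o(1)$ in every $C^k$. Use a cutoff function to replace $g$ by this flat metric in the tubes of radius $ca/6$, and call the result $g_a^0$.

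Fix $0\le\eta\in C_c^\infty(B(0,c/8))$, radial, with $\int\eta=1$. The tube of radius $ca/6$ about $\Gamma_{a,s}$, with the function $\beta_2(s)\eta(x'/a)$, is a round switch for $g_a^0$. Let $g_a^1$ be obtained by turning on all these switches. Properties (a) and (b) hold for small $a$.

If $Q$ is off, then $g$ is good and $g_a^0\to g$ uniformly, so $\D(g_a^0,g)\to0$ by Lemma \ref{crit}. It remains to show that $\D(g_a^1,g^\beta)\to0$ when $g^\beta$ is good.

\emph{The flow.} By the claim, every limit of $a^{-2}g_a^1$ is a product $u_0|dx|^2+dz^2$, where $u_0-1$ is a sum of bounded multiples of $\eta$ centred at $c$-separated points. In every square of side $\sigma\geq1$, the integral of $u_0-1$ is $\beta(q)\sigma^2+O(\sigma)$, uniformly over all limits. Here we set $\beta(q)=0$ if $q\notin Q$ or there is no limit point. When $\beta(q)>0$ the lines are vertical. So in all cases the corresponding limit of $a^{-2}g^\beta$ is $(1+\beta(q))|dx|^2+dz^2$.

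By Lemma \ref{2d}, the flows $u(t)$ of all these limits have curvature bounded by one constant $C_0$ for all time. By Lemma \ref{hom}, applied to parabolic blow-downs,
\begin{equation}\label{unif}
\sup_{\R^2}|u(\tau)-1-\beta(q)|\to0\quad\text{as }\tau\to\infty,\text{ uniformly over all limits.}
\end{equation}

Now fix $\tau$. The metrics $a^{-2}g_a^1$ have uniformly bounded geometry. Consider their flows on any subinterval $[0,\tau']\subset[0,\tau]$ on which the curvature is at most $C_0+1$. By Shi's estimates they subconverge smoothly, in normal coordinates for $a^{-2}g$ about any points $q_a$. By uniqueness the limit is $u(t)|dx|^2+dz^2$, whose curvature is at most $C_0$. So for small $a$ the curvature never reaches $C_0+1$ on $[0,\tau]$, and the convergence holds up to time $\tau$.

Finally let $\tau=\tau_a\to\infty$ sufficiently slowly, and put $s_a=a^2\tau_a$. By \eqref{unif}, $g_a^1(s_a)\to g^\beta$ uniformly. We may also assume that $s_a^\gamma a^{-2}\to0$. Lemma \ref{crit} applies with $\Psi_a=\mathrm{id}$.
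\end{proof}

\section{Localising switches}\label{S:local}

The aim of this section is the following.

\begin{proposition}\label{local}
Let $Q=\overline D\times\R/L\Z$ be a round switch of a circuit with base metric $g$. Let $J\subset\R/L\Z$ be an open arc, and let $\eps,R_0>0$. Then there is a circuit within distance $\eps$ in which $Q$ is replaced by finitely many rectangular switches with the same label, such that:
\begin{enumerate}
\item[(a)] the new switches lie in $D\times J$;
\item[(b)] the new base metric $g'$ equals $g$ outside $Q$, and for $o\notin Q$,
\[
\min\{d_{g'}(o,\cdot),R_0\}\geq\min\{d_g(o,\cdot),R_0\}.
\]
\end{enumerate}
\end{proposition}

\subsection{A cigar passing through a warped region}

We first describe what happens inside one finger, rescaled to have radius one. Flows of warped products were studied by List \cite{Lis} and by Lott and Sesum \cite{LS}. We need estimates that are uniform over a very long time.

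\begin{lemma}\label{inner}
Fix constants $C_k$, $k\geq0$, and let $\Lambda$ be large. On $\R^2\times S^1$ consider the metric
\[
dr^2+\tanh^2r\,d\theta^2+e^{2y(r)}dz^2.
\]
Assume that $y$ is constant near $r=0$ and vanishes for $r\geq r_1$, where $r_1\le C_0\Lambda$, and that
\[
|y|\le C_0\log\Lambda,\qquad|y'|\le\delta:=C_0\Lambda^{-1}\log\Lambda,\qquad|y^{(k)}|\le C_k\quad(k\geq2).
\]
Then the Ricci flow exists until time $\tau=(r_1+\Lambda)/2$. It has the form $\bar g+e^{2y}dz^2$ with $\bar g=dr^2+\phi^2d\theta^2$, where $r$ is now the distance from the tip at time $t$, and primes denote $r$-derivatives. The following hold, with constants independent of $\Lambda$.
\begin{enumerate}
\item[(a)] The curvature and all its derivatives are bounded. Also $y\geq\min y(\cdot,0)$, $0\le\phi'\le1$ and $1-\phi'\le C\phi$.
\item[(b)] On the region where initially $r_1+3\Lambda\le r\le r_1+4\Lambda$, the flow differs from the static metric $dr^2+d\theta^2+dz^2$ by $O(\Lambda^{-\infty})$ in every $C^k$. The $\bar g$-area enclosed by each circle in this region decreases by $4\pi\tau+o(\Lambda)$ over $[0,\tau]$.
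\item[(c)] At time $\tau$ we have $y=O(\Lambda^{-\infty})$ everywhere, in every $C^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The form of the metric is preserved by uniqueness, since the rotations and reflections in $\theta$ and $z$ are isometries. Let $\Box$ be the heat operator of the three-dimensional flow. Put
\[
\bar R=-2\phi''/\phi,\qquad q=y'^2,\qquad S=\bar R-q,\qquad A=\int_0^r\phi\,dr.
\]
After pulling back by the flow of $-\bar\nabla y$, the equations become $\partial_t\bar g=-\bar R\bar g+2\,dy\otimes dy$ and $\partial_ty=\bar\Delta y$, and $\Box$ becomes $\partial_t-\bar\Delta$. Direct computation gives
\begin{gather*}
\Box y=0,\qquad\Box q=-2|\bar\nabla^2y|^2-2q^2,\qquad\Box S=S^2+q^2+2(\bar\Delta y)^2,\\
\Box|\bar\nabla^2y|^2\le C(|\bar R|+q)|\bar\nabla^2y|^2,\\
\Box\log\phi=0,\qquad\Box\phi^2=-4\phi'^2,\qquad\Box\phi'=S\phi',\qquad\Box A=-2+\int_0^rq\phi\,dr.
\end{gather*}

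\emph{Curvature bounds.} The maximum principle gives $y\geq\min y(\cdot,0)$, $q\le\delta^2$, $S\geq-\delta^2$, $\phi\le1$ and $\phi'\geq0$. It also gives $\phi'\le1$, because $\phi'=1$ at the tip and $\Box\phi'\le-2(\phi'/\phi)\phi''$ elsewhere.

Let $Z=S+2q$. Since $(\bar\Delta y)^2\le2|\bar\nabla^2y|^2$,
\[
\Box Z\le S^2=SZ-2qS\le SZ+2\delta^4.
\]
Put $c(t)=\delta^2+6\delta^4t$. As $\delta^2\tau\to0$, we have $c\le2\delta^2$, and so $\dot c\geq c^2+2\delta^4$. Let
\[
B=4\exp\Big(\int_0^tc\Big)\phi'+c.
\]
Initially $\bar R=4\phi'$, so $Z\le B$. Using $S\le Z$, we find
\[
\Box(Z-B)\le(S+c)(Z-B)+c^2+2\delta^4-\dot c\le(S+c)(Z-B).
\]
Hence $Z\le B$ for $t\le\tau$, and $|\bar R|\le C$. Then $|\bar\nabla^2y|^2+Cq$ is a subsolution for a suitable $C$, so $\bar\nabla^2y$ is bounded. This bounds the three-dimensional curvature, so the flow exists until time $\tau$, and Shi's estimates apply.

Since $|\phi''|\le C\phi$ and $\phi'\geq0$, we have $\phi\geq C^{-1}\min\{r,1\}$ and $1-\phi'\le C\phi$. This proves (a).

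\emph{A barrier.} Let $\mathcal A=e^{-\delta^2t}A+2t$. Then $|\nabla\mathcal A|\le1$ and $\Box\mathcal A\le2\delta^2t$. For $t\le\tau$ and large $\Lambda$, it follows that
\[
B_b=\exp\big((b-\mathcal A)\Lambda^{-1/2}+2t\Lambda^{-1}\big)
\]
is a supersolution of the heat equation, for every constant $b$. Initially $r-1\le A\le r$, so the maximum principle gives
\begin{equation}\label{ybar}
|y|\le C_0\log\Lambda\cdot B_{r_1}.
\end{equation}
At time $\tau$ we have $\mathcal A\geq2\tau=r_1+\Lambda$ everywhere. So $|y|\le C\log\Lambda\,e^{-\sqrt\Lambda}$, and (c) follows by interpolation with the bounds in (a).

On $\{A\geq1\}$ the function $-\log\phi$ is bounded and solves the heat equation. Initially it is at most $Ce^{-A}$, and on $\{A=1\}$ we have $\mathcal A\le1+2\tau$. Hence
\begin{equation}\label{phibar}
0\le-\log\phi\le CB_{1+2\tau}\qquad\text{on }\{A\geq1\}.
\end{equation}
At a fixed point of the original Ricci flow,
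\begin{equation}\label{area}
\partial_tA=2(\phi'-1)+\phi y'+\int_0^rq\phi\,dr\geq-2-\delta.
\end{equation}
So in the region of (b) we have $\mathcal A\geq r_1+3\Lambda-o(\Lambda)$ for all $t\le\tau$. By \eqref{ybar} and \eqref{phibar}, both $y$ and $\log\phi$ are $O(\Lambda^{-\infty})$ within unit distance of this region. By interpolation, so are all their derivatives in the region, and hence so are the curvature and its derivatives. Integrating in time gives the first assertion of (b). The second follows from \eqref{area}, which now reads $\partial_tA=-2+O(\delta^2\Lambda)$.
\end{proof}

\subsection{The new metric}

We begin the proof of Proposition \ref{local}. As before, we fix the settings of the other switches and regard them as part of $g$.

Fix $\nu\in(0,1)$ with
\begin{equation}\label{nu}
\gamma(2-\nu)>4+2\nu,
\end{equation}
which is possible because $\gamma>2$. Put $\mu=1+\max\beta$. Take a proper closed arc $J'\subset J$. Choose nonnegative smooth functions $b_1\not\equiv0$, supported in $(7,8)$, and $b_2$, supported in the interior of $J'$ and with mean value $1$ on $\R/L\Z$. For a large constant $U$, put
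\[
\ell_0=10,\qquad\ell_1=9+\int_7^8\sqrt{1+Ub_1},\qquad\alpha_i=\ell_i/\ell_1.
\]
Thus $\alpha_1=1$, and $\alpha_0\to0$ as $U\to\infty$. With $N$ as in Proposition \ref{stab}, we define for small $a>0$
\[
\ell=a^{-\nu},\qquad\rho=\frac{\mu a^{2+\nu}}{2\pi\ell_1},\qquad\vartheta=a^{2-\nu},\qquad w=a^{20N+20}.
\]
The fingers will have spacing at least $a$, length comparable to $\ell$ and radius $\rho$. Deep inside them the circle $\R/L\Z$ is shrunk by the factor $w$. We will follow the flow for a time comparable to $\vartheta$.

Constants $C$ may depend on everything except $a$. A quantity is \emph{negligible} if it and all its covariant derivatives are $O(a^k)$ for every $k$.

\emph{The positions of the fingers.} Tile the plane by squares of side $a\lceil a^{-\nu/4}\rceil$. In each tile $Y$, choose $\lfloor(\mu a^2)^{-1}\int_Y\beta\rfloor$ of the points of $a\Z^2\cap Y$. The set $P$ of chosen points lies well inside a fixed disc $D_1\Subset D$. If $\chi\in C_c^\infty(\R^2)$ and $x_a\to x_\infty$, then
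\begin{equation}\label{equi}
\mu a^2\sum_{p\in P}\chi_a(p)\to\beta(x_\infty)\int\chi,\qquad\text{where }\chi_a(x)=\vartheta^{-1}\chi\big((x-x_a)/\sqrt\vartheta\big).
\end{equation}

\emph{The fingers.} Fix a smooth function $\psi(s)\geq\max\{1,s^{-2}\}$, equal to $s^{-2}$ for $s\le\frac12$ and to $1$ for $s\geq2$. On $\R^2\setminus P$, let $u_0=\psi(|x-p|/\rho)$ near each $p\in P$, and $u_0=1$ elsewhere. Near $p$ define the \emph{depth}
\[
\sigma=\rho\log\big(\rho/(2|x-p|)\big).
\]
On $\{\sigma\geq0\}$ the metric $u_0|dx|^2$ is the half-cylinder $d\sigma^2+\rho^2d\theta^2$.

We close this cylinder with a cigar. On $\{\sigma\geq9\ell+1\}$ we use the metric $\rho^2|dx|^2/(|x-p|^2+\varrho^2)$, where $\varrho$ is the Euclidean radius of the circle $\{\sigma=10\ell\}$. On $\{9\ell\le\sigma\le9\ell+1\}$ the two metrics differ negligibly, and we interpolate between them. This gives a smooth metric $\bar g_a$ on $D$.

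Let $y=\zeta(\sigma/\ell)\log w$ in the fingers and $y=0$ elsewhere, where $\zeta$ is a fixed monotone function equal to $0$ on $(-\infty,5]$ and to $1$ on $[6,\infty)$. The new base metric is
\[
g_a^0=\bar g_a+e^{2y}dz^2\quad\text{on }Q,\qquad g_a^0=g\quad\text{elsewhere}.
\]
We have $g_a^0\geq g$ outside the sets $\{\sigma\geq5\ell\}$, and these lie at distance at least $5\ell$ from $M\setminus Q$. So Proposition \ref{local}(b) holds for small $a$.

\emph{The new switches.} Where $7\ell\le\sigma\le8\ell$, we have $g_a^0=d\sigma^2+w^2dz^2+\rho^2d\theta^2$. The solid torus $\{7\ell\le\sigma\le8\ell,\ z\in J'\}$, with the function $Ub_1(\sigma/\ell)b_2(z)$, is a rectangular switch whose circle is the $\theta$-circle. We take one such switch in each finger, so that (a) holds. Let $g_a^1$ be obtained by turning them all on.

\begin{claim}\label{claim}
Let $i\in\{0,1\}$, and suppose that $g^{\alpha_i\beta}$ is good. Then $g_a^i$ is good for small $a$, and $\D(g_a^i,g^{\alpha_i\beta})\to0$.
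\end{claim}

The claim implies Proposition \ref{local}. If $Q$ is on, we use it with $i=1$. If $Q$ is off, then $g$ is good, and by Lemma \ref{crit} we can fix $U$ so large that $g^{\alpha_0\beta}$ is good and $\D(g^{\alpha_0\beta},g)<\eps/2$. We then use the claim with $i=0$.

\subsection{Following the flow}

\begin{proof}[Proof of Claim \ref{claim}]
Let $G^0=g_a^0$, and let $G^1$ be defined in the same way as $g_a^1$ but with $b_2$ replaced by its mean value $1$. Both are warped products over $D$. In the base of $G^i$, each finger $\{\sigma\geq0\}$ has area
\begin{equation}\label{mass}
2\pi\rho\ell(\ell_i+o(1))=(\alpha_i\mu+o(1))a^2.
\end{equation}
We apply Proposition \ref{stab} on three consecutive time intervals. Each time we reset the clock, and take as initial metric the final metric $\hat g+h$ of the previous application.

\medskip\noindent\emph{Step 1: the new switches spread around the short circle.} This step is omitted if $i=0$. Let $v(z,s;\xi)$ solve
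\[
\partial_sv=\partial_z^2\log v\quad\text{on }\R/L\Z,\qquad v(z,0;\xi)=1+Ub_1(\xi)b_2(z).
\]
This family does not depend on $a$. We have $1\le v\le C$, and the mean $\bar v=1+Ub_1(\xi)$ is conserved. The identity $\frac d{ds}\int(v-\bar v)^2=-2\int v_z^2/v$ and parabolic regularity show that $v\to\bar v$ exponentially in every $C^k$. The same holds for all $\xi$-derivatives, by induction: each $f=\partial_\xi^k(v-\bar v)$ has mean zero and solves $\partial_sf=\partial_z^2(f/v)$ up to exponentially decaying terms.

For $0\le t\le\tau_1:=w^2\log^2a$, let
\[
\hat g(t)=v(z,t/w^2;\sigma/\ell)\,(d\sigma^2+w^2dz^2)+\rho^2d\theta^2\qquad\text{where }7\ell\le\sigma\le8\ell,
\]
and let $\hat g(t)=g_a^0$ elsewhere. This is smooth, and $\hat g(0)=g_a^1$. In the displayed region $E=-(\partial_\sigma^2\log v)(d\sigma^2+w^2dz^2)$, and elsewhere $E=2\Ric(g_a^0)$. Thus
\[
|\nabla^k\Rm|\le Cw^{-2-k},\qquad|\nabla^kE|\le C\rho^{-2}w^{-k}.
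\]
Proposition \ref{stab} applies with $\Theta=C\log^2a$ and $\eps=Cw^2\rho^{-2}\log^{12}a$, and gives $|h|\le w^2a^{-7}$. The metric $\hat g(\tau_1)$ differs negligibly from $G^1$.

\medskip\noindent\emph{Step 2: the cigars pass through the warped regions.} We now start within $2w^2a^{-7}$ of $G^i$. We patch together three exact flows.

\emph{The inner flow.} After scaling by $\rho^{-2}$, each finger of $G^i$ differs negligibly from part of a metric as in Lemma \ref{inner}. Here $\Lambda=\ell/\rho$, the coordinate $r$ is the distance from the tip, and $r=r_1$ corresponds to $\sigma=5\ell$. Scale the flow of that lemma back, and let $\tau_2=\rho^2\tau$, which is comparable to $a^2$. This time is the same for all fingers. On $\{\ell\le\sigma\le2\ell\}$ the inner flow differs negligibly from the static flat metric.

\emph{The outer flow.} Let $u(t)$ be the flow of $u_0$ on $\R^2\setminus P$ given by Lemma \ref{2d}. The outer flow is $u(t)|dx|^2+dz^2$. For $t\le\vartheta$ we have
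\begin{equation}\label{ubound}
0\le\log u\le\log u_0+C|\log a|.
\end{equation}
For $p\in P$, the function $v_p=\log(u|x-p|^2/\rho^2)$ solves the heat equation along the flow, and it is nonnegative because it is so initially. In the end at $p$ it follows that $|\nabla\sigma|\le1$. Since $\sigma$ is harmonic, $e^{t-\sigma}$ is a supersolution there. On $\{\sigma\geq0\}$ the function $v_p$ vanishes initially, so \eqref{ubound} gives
\[
0\le v_p\le C|\log a|\,e^{t-\sigma}.
\]
By parabolic regularity, the outer flow differs negligibly from the static flat metric on $\{\sigma\geq\ell/2\}$.

Similarly, on a half-plane disjoint from $D_1$, let $d$ be the Euclidean distance to the boundary. Then $\exp(t/\vartheta-d/\sqrt\vartheta)$ is a supersolution, and comparing $\log u$ with a multiple of it shows that $u-1$ is negligible at any fixed positive distance from $D_1$.

\emph{The ambient flow.} This is $g(t)$. Since $g$ is flat on $Q$, all time derivatives of $g(t)$ vanish at $t=0$ in the interior of $Q$. So $g(t)-g$ is negligible on compact subsets of that interior, for $t\le2\vartheta$.

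We define $\hat g(t)$, $t\in[0,\tau_2]$, to be the inner flow on the sets $\{\sigma\geq2\ell\}$ and the ambient flow outside $Q$ and near $\partial Q$. Between these we use the outer flow, except on the annuli $\{\ell\le\sigma\le2\ell\}$ and on one fixed annulus in $D\setminus\overline{D_1}$. On each such annulus, both neighbouring flows differ negligibly from the same static flat metric. We use cutoff functions to pass from each of them to that metric, so that $\hat g$ is exactly static in the middle of the annulus.

Then $|\nabla^k\Rm|\le C\rho^{-2-k}$, and both $E$ and $\hat g(0)-G^i$ are negligible. Proposition \ref{stab} applies with $\Theta=C\tau_2\rho^{-2}\le a^{-5}$ and $\eps=w^2a^{-8}$. It gives $|h|\le w^2a^{-8-5N}$.

\medskip\noindent\emph{Step 3: the area of the fingers is averaged over $D$.} By Lemma \ref{inner}(c), inside the fixed static annulus the metric $\hat g(\tau_2)$ differs negligibly from the product of its base metric with $dz^2$.

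This base metric is conformal to $|dx|^2$ outside the discs $B_p=\{\sigma\geq3\ell/2\}$. On $B_p$ it is rotationally symmetric, and near $\partial B_p$ it is the cylinder. So there is a radial diffeomorphism $\Xi$, supported in these discs, after which the base metric is $u^*|dx|^2$ throughout. We extend $u^*$ by $1$ to $\R^2$.

Write the metric on $B_p$ as $dr^2+\phi^2d\theta^2$. Then $\partial_r\log u^*=2(\phi'-1)/\phi$, which lies in $[-C/\rho,0]$ by Lemma \ref{inner}(a). Together with the bounds for the outer flow, this shows that $u^*\geq1$, and that $u^*$ satisfies the hypotheses of Lemma \ref{2d} on $\R^2$. Let $u^*(t)$ be its flow.

We compute the weak limit of $u^*$ at scale $\sqrt\vartheta$. Let $\chi_a$ be as in \eqref{equi}, and let $X=\R^2\setminus\bigcup_pB_p$. The discs $B_p$ have Euclidean radius $O(a^\infty)$, and $v_p$ is negligible near their boundaries. So Green's formula gives
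\[
\frac d{dt}\int_X\chi_au=\int_X\log u\;\Delta_0\chi_a+4\pi\sum_p\chi_a(p)+O(a^\infty).
\]
The first term on the right is $O(\vartheta^{-1}|\log a|)$, by \eqref{ubound} and the estimate $\int_{B(p,2\rho)}\log u_0\le C\rho^2$. Since $\tau_2\le Ca^2$, its time integral tends to zero. On the other hand, by Lemma \ref{inner}(b), the area of each $B_p$ has decreased during Step 2 by $4\pi\tau_2+o(a^2)$. The two terms involving $4\pi\tau_2$ cancel. By \eqref{mass} and \eqref{equi}, and since $\sum_p|\chi_a(p)|\le Ca^{-2}$,
\[
\int\chi_au^*=\int\chi+\alpha_i\mu a^2\sum_p\chi_a(p)+o(1)\to(1+\alpha_i\beta(x_\infty))\int\chi.
\]
Apply Lemma \ref{hom} to $u^*(x_a+\sqrt\vartheta\,x,\vartheta t)$. Since the convergent sequence $x_a$ was arbitrary,
\begin{equation}\label{final}
u^*(\cdot,\vartheta)\to1+\alpha_i\beta\qquad\text{uniformly on }\overline D.
\end{equation}

The half-plane argument of Step 2 shows again that $u^*(t)-1$ is negligible at any fixed positive distance from $D_1$, for $t\le\vartheta$. So we can patch $u^*(t)|dx|^2+dz^2$ to the ambient flow $g(\tau_2+t)$ as before. This defines $\hat g(t)$ for $t\in[0,\vartheta]$, with negligible $E$. Proposition \ref{stab} applies with $\Theta=C\vartheta\rho^{-2}\le a^{-5}$ and $\eps=w^2a^{-9-5N}$. It gives
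\[
|h|\le w^2a^{-9-10N}\le w^{3/2}.
\]

\medskip\noindent\emph{Step 4: conclusion.} Let $s_a\le2\vartheta$ be the total time elapsed. Let $\Psi_a$ be the composition of the diffeomorphisms $\Phi$ from the three steps with $\Xi$, in the order in which they arose. By \eqref{final}, $(\Psi_a)_*g_a^i(s_a)\to g^{\alpha_i\beta}$ uniformly. We check the other hypotheses of Lemma \ref{crit}.

By \eqref{stab2}, the curvature of $g_a^i(t)$ is at most $Cw^{-2}$ for $t\le2\tau_1$, and at most $C\rho^{-2}+C/t$ for $2\tau_1\le t\le s_a$. We have $\tau_1^\gamma w^{-2}\to0$, and $\vartheta^\gamma\rho^{-2}\to0$ by \eqref{nu}. Hence $t^\gamma|\Rm|\to0$ uniformly on $[0,s_a]$.

To bound the displacement, let $\pi:M\to M$ be the map given near each $\{p\}\times\R/L\Z$ by
\[
\pi(x,z)=\big(p+\zeta_1(|x-p|/\rho)(x-p),\,z\big),
\]
and by the identity elsewhere. Here $\zeta_1$ is a fixed smooth function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Then $\pi$ moves points by $O(\rho)$, and $\pi\circ\Xi=\pi$.

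In all three steps we have $\pi^*g\le Cw^{-2}\hat g(t)$. Indeed, on the sets $\{|x-p|\le\rho\}$ we have $\pi^*g=dz^2\le2w^{-2}\hat g(t)$, and outside them $\pi^*g\le Cg\le C\hat g(t)$. By \eqref{stab1}, in each step the $\hat g(t)$-speed of $\Phi_t$ has time integral at most $w^{3/2}$. Therefore
\[
d_*(x,\Psi_a(x))\le C\rho+Cw^{1/2}\to0.
\]
Lemma \ref{crit} now proves the claim, and with it Proposition \ref{local}.
\end{proof}

\section{Obtaining non-uniqueness}\label{S:final}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\eps\le1$. Choose an exhaustion $K\subset K_0\subset K_1\subset\cdots$ of $M$ by compact sets, each in the interior of the next, such that no component of any $M\setminus K_j$ is relatively compact. Fix $o\in K_0$.

\emph{The iteration.} We construct circuits with base metrics $g_j$, and times $t_j\in(0,T]$ for $j\geq1$. We start from $g_0=g_*$ with no switches. Writing $\eps_j=2^{-j}\min\{\eps,t_1^\gamma,\dots,t_j^\gamma\}$, we require the following.
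\begin{enumerate}
\item[(1)] The switches of the $j$th circuit are rectangular, lie outside $K_j$, and have labels at most $j$. Also $g_{j+1}=g_j$ on $K_j$.
\item[(2)] $\D(g_{j+1}^\omega,g_j^\omega)<\eps_j/2$ for all $\omega$.
\item[(3)] $\min\{d_{g_{j+1}}(o,\cdot),j\}\geq e^{-2^{-j}}\min\{d_{g_j}(o,\cdot),j\}$.
\item[(4)] If $\omega_j=1$ and $\omega_j'=0$, then $\sup|\Rm(g_j^\omega(t_j))|>\sup|\Rm(g_j^{\omega'}(t_j))|+3$.
\end{enumerate}

Given the $j$th circuit, we treat its switches one at a time. For a switch $Q$, take the component of $M\setminus K_j$ containing $Q$, and remove from it the other switches currently present. Since these are disjoint solid tori, the resulting open set $\Omega$ is connected, and it is not relatively compact. Apply Proposition \ref{route} with $O=\Omega\setminus(K_{j+1}\cup Q)$. Then apply Proposition \ref{local} to each of the resulting round switches, with $R_0\geq j$ and with an arc $J$ such that $\overline{D'}\times J\subset O$. After finitely many steps, all switches are rectangular and lie outside $K_{j+1}$.

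We then add a switch with label $j+1$. Take a circle in a small ball disjoint from $K_{j+1}$ and from the other switches. Using Fermi coordinates, we make a thin tube about it a flat product, by an arbitrarily small $C^0$ change of the metric. In this tube we place a rectangular switch whose function $\beta$ is very small in $C^0$. We choose $\beta$ so that the curvature of $(1+\beta)|dx|^2$ is so large that the inequality in (4), for the index $j+1$, holds at time zero. By continuity it also holds at some time $t_{j+1}>0$. By Lemma \ref{crit}, these changes move the circuit by an arbitrarily small distance.

Taking the errors in all these steps small enough, we obtain (1)--(4). By (2),
\begin{equation}\label{cauchy}
\D(g_j^\omega,g_k^\omega)<\eps_k\qquad\text{for }j\geq k.
\end{equation}

\emph{The initial metric.} By (1), there is a smooth metric $g_\infty$ such that $g_j^\omega=g_\infty$ on $K_j$ for all $j$ and $\omega$. In particular $g_\infty=g_*$ on $K$.

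To see that $g_\infty$ is complete, take a curve that starts at $o$ and leaves every compact set, and fix $k$. As $g_k$ is complete, some compact initial segment ends at a point $x$ with $d_{g_k}(o,x)\geq k$. This segment lies in $K_j$ for large $j$. So by (3) its $g_\infty$-length is at least $d_{g_j}(o,x)\geq e^{-2}k$. Since $k$ is arbitrary, the curve has infinite length.

\emph{The flows.} Fix $\omega$. By \eqref{cauchy}, the curvature of $g_j^\omega(t)$ is at most $\sup|\Rm(g_*(t))|+\eps t^{-\gamma}$. On any compact set the initial metrics are eventually equal to $g_\infty$. So Theorem \ref{A:pseudo} bounds the curvature there for a short time, with a bound and a time that do not depend on $j$. By Shi's local estimates, all derivatives of the curvature are bounded on compact subsets of $M\times[0,T]$, uniformly in $j$.

Integrating the flow equation from $t=0$ gives uniform local bounds for the metrics, their inverses and all their derivatives. A subsequence therefore converges in $C^\infty_{\rm loc}(M\times[0,T])$ to a Ricci flow $g_\omega(t)$ with $g_\omega(0)=g_\infty$. This proves (i).

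Let $t>0$, and choose $k$ with $\eps_k\le t$. By \eqref{cauchy}, for each $j\geq k$ there is an $e$-bi-Lipschitz diffeomorphism from $(M,g_j^\omega(t))$ to $(M,g_k^\omega(t))$ that moves points by at most $1$ in $d_*$. Since $g_k^\omega(t)$ is tame, there is $c_k>0$ such that
\[
d_{g_j^\omega(t)}(o,x)\geq c_k(d_*(o,x)-2)\qquad\text{for all }j\geq k\text{ and }x\in M.
\]
Lengths of curves converge, so the same inequality holds for $g_\omega(t)$. Thus $g_\omega(t)$ is complete. The same diffeomorphisms give a uniform lower bound for the volumes of unit balls. With the curvature bound and Shi's estimates, this proves (ii).

\emph{The flows are distinct.} The diffeomorphisms in Definition \ref{defD} move points by a bounded amount, and closed $d_*$-balls are compact. So \eqref{cauchy} passes to the limit in both directions, and gives
\[
\Big|\sup_M|\Rm(g_\omega(t))|-\sup_M|\Rm(g_k^\omega(t))|\Big|\le\eps_kt^{-\gamma}.
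\]
At $t=t_k$ the right-hand side is at most $1$. If $\omega_k\ne\omega_k'$, then (4) shows that $g_\omega(t_k)$ and $g_{\omega'}(t_k)$ have different values of $\sup|\Rm|$. If the two flows were isometric at one positive time, then by forward and backward uniqueness (Theorem \ref{A:basic}) they would be isometric at all positive times, including $t_k$. This proves (iii).
\end{proof}

\appendix
\section{Appendix}

We collect here the results quoted above.

\begin{theorem}[\cite{Shi,CZ,Kot10}, {\cite[Chapter 14]{Cho}}]\label{A:basic}
A complete metric with $|\Rm|\le k_0$ has a complete Ricci flow with $|\Rm|\le2k_0$ for $t\le c(n)/k_0$, and this flow continues for as long as its curvature stays bounded. Two complete flows with bounded curvature on a compact time interval that agree at one time agree at all times.

A curvature bound on a parabolic neighbourhood gives interior bounds for all derivatives of the curvature. These bounds extend to the initial time if the corresponding derivatives are bounded initially.
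\end{theorem}

The next statement is the standard theory of the Ricci-DeTurck flow \cite{Shi,Sim}. The time dependence of the background contributes only the term $-E$ in \eqref{hevol}. The estimates are the usual interior estimates, applied in exponential charts.

\begin{theorem}\label{A:DT}
Let $\hat g(t)$ be a smooth family of uniformly tame metrics, and let $E=\partial_t\hat g+2\Ric(\hat g)$. The equation
\[
\partial_t\tilde g=-2\Ric(\tilde g)+\mathcal L_V\tilde g,\qquad V^k=\tilde g^{ij}(\tilde\Gamma^k_{ij}-\hat\Gamma^k_{ij}),
\]
with tame initial data has a tame solution for as long as $h=\tilde g-\hat g$ is smaller than a universal constant $\eps_0$. Its pull-back by the flow of $-V$ is a Ricci flow. In terms of the connection and curvature of $\hat g$,
\begin{equation}\label{hevol}
\partial_th_{ij}=\tilde g^{ab}\nabla_a\nabla_bh_{ij}+2\Rm(h)_{ij}-R_i^kh_{kj}-R_j^kh_{ik}-E_{ij}+O(|\nabla h|^2+|\Rm||h|^2).
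\end{equation}
If $|h|\le\eta\le\eps_0$, and $|\nabla^k\Rm|\le r^{-2-k}$ and $|\nabla^kE|\le\eta r^{-2-k}$ for $k\le10$, then $|\nabla^kh|\le C\eta\min\{t,r^2\}^{-k/2}$ for $k=1,2$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 10.3]{Per}, \cite{Lu}}]\label{A:pseudo}
For each $n$ and $v>0$ there is $c>0$ such that the following holds. Let $g(t)$, $t\in[0,T]$, be a complete $n$-dimensional Ricci flow with bounded curvature. Suppose that at time zero the ball $B(x,r)$ has $|\Rm|\le r^{-2}$ and volume at least $vr^n$. Then $|\Rm|(x,t)\le(cr)^{-2}$ for $t\le\min\{T,(cr)^2\}$.
\end{theorem}

\begin{theorem}[Topping--Yin {\cite{TY17}, \cite[Theorem 2.1]{TY24}}]\label{A:TY}
Let $u$ be a smooth positive solution of \eqref{log} on $B_{2r}\times[0,T)$. If $t\in(0,T)$ satisfies $2\pi t\geq\int_{B_{2r}}u(\cdot,0)$, then $\sup_{B_r}u(\cdot,t)\le Cr^{-2}t$, where $C$ is universal.
\end{theorem}

\begin{thebibliography}{Ham88}
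\small
\bibitem[AC]{AC} G. Anderson and B. Chow, A pinching estimate for solutions of the linearized Ricci flow system on 3-manifolds, \emph{Calc. Var. Partial Differential Equations} 23 (2005).
\bibitem[BK]{BK} R. Bamler and B. Kleiner, Uniqueness and stability of Ricci flow through singularities, \emph{Acta Math.} 228 (2022).
\bibitem[Che]{Che} B.-L. Chen, Strong uniqueness of the Ricci flow, \emph{J. Differential Geom.} 82 (2009).
\bibitem[CZ]{CZ} B.-L. Chen and X.-P. Zhu, Uniqueness of the Ricci flow on complete noncompact manifolds, \emph{J. Differential Geom.} 74 (2006).
\bibitem[Cho]{Cho} B. Chow et al., \emph{The Ricci flow: techniques and applications, Part II}, Amer. Math. Soc., 2008.
\bibitem[Flo]{Flo} L. Flower, On the uniqueness of Ricci flows from certain Alexandrov spaces, arXiv:2610.03129.
\bibitem[FLS]{FLS} L. Flower, M.-C. Lee and F. Schulze, Uniqueness of Ricci flows from singular initial data, arXiv:2611.06814.
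\bibitem[GT]{GT} G. Giesen and P. M. Topping, Ricci flows with bursts of unbounded curvature, \emph{Comm. Partial Differential Equations} 41 (2016).
\bibitem[Gre]{Gre} R. E. Greene, Complete metrics of bounded curvature on noncompact manifolds, \emph{Arch. Math.} 31 (1978).
\bibitem[Ham82]{Ham82} R. S. Hamilton, Three-manifolds with positive Ricci curvature, \emph{J. Differential Geom.} 17 (1982).
\bibitem[Ham88]{Ham88} R. S. Hamilton, The Ricci flow on surfaces, \emph{Contemp. Math.} 71 (1988).
\bibitem[HP]{HP} S. Huang and Z. Peng, Pseudolocality and strong uniqueness for complete Ricci flows, arXiv:2610.18364.
\bibitem[KX]{KX} D. Kazaras and K. Xu, Drawstrings with flexibility in the Geroch conjecture, preprint (2023).
\bibitem[Kot10]{Kot10} B. Kotschwar, Backwards uniqueness for the Ricci flow, \emph{Int. Math. Res. Not.} (2010).
\bibitem[Kot14]{Kot14} B. Kotschwar, An energy approach to the problem of uniqueness for the Ricci flow, \emph{Comm. Anal. Geom.} 22 (2014).
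\bibitem[Lee]{Lee} M.-C. Lee, Uniqueness of Ricci flow with scaling invariant estimates, arXiv:2503.20292.
\bibitem[LNN]{LNN} M.-C. Lee, A. Naber and R. Neumayer, $d_p$-convergence and $\epsilon$-regularity theorems for entropy and scalar curvature lower bounds, \emph{Geom. Topol.} 27 (2023).
\bibitem[Lis]{Lis} B. List, Evolution of an extended Ricci flow system, \emph{Comm. Anal. Geom.} 16 (2008).
\bibitem[LS]{LS} J. Lott and N. Sesum, Ricci flow on three-dimensional manifolds with symmetry, \emph{Comment. Math. Helv.} 89 (2014).
\bibitem[Lu]{Lu} P. Lu, A local curvature bound in Ricci flow, \emph{Geom. Topol.} 14 (2010).
\bibitem[Per]{Per} G. Perelman, The entropy formula for the Ricci flow and its geometric applications, arXiv:math/0211159.
\bibitem[Shi]{Shi} W.-X. Shi, Deforming the metric on complete Riemannian manifolds, \emph{J. Differential Geom.} 30 (1989).
\bibitem[Sim]{Sim} M. Simon, Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature, \emph{Comm. Anal. Geom.} 10 (2002).
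\bibitem[Top12]{Top12} P. M. Topping, Uniqueness and nonuniqueness for Ricci flow on surfaces: reverse cusp singularities, \emph{Int. Math. Res. Not.} (2012).
\bibitem[Top15]{Top15} P. M. Topping, Uniqueness of instantaneously complete Ricci flows, \emph{Geom. Topol.} 19 (2015).
\bibitem[TY17]{TY17} P. M. Topping and H. Yin, Sharp decay estimates for the logarithmic fast diffusion equation and the Ricci flow on surfaces, \emph{Ann. PDE} 3 (2017).
\bibitem[TY24]{TY24} P. M. Topping and H. Yin, Smoothing a measure on a Riemann surface using Ricci flow, \emph{Ars Inven. Anal.} (2024), Paper No. 4.
\end{thebibliography}

\end{document}
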